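\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill$\square$\par}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\var}{\varphi}
\newcommand{\para}[1]{\bigskip\noindent{\bf #1}\ \ }
\newcommand{\pf}{\medskip{\bf Proof.}\ }
\begin{document}
\setlength{\baselineskip}{16pt}

\begin{center}
{\LARGE Eight exponentials}

\bigskip
{\large Generating the automorphism group of a free group factor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{quote}
{\bf Abstract.} We prove that the automorphism group of the free group factor
$L(F(n))$ is generated by its one-parameter subgroups, algebraically and with a
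uniform bound. Every automorphism is a product of eight involutions, each the
exponential of a linear trace-preserving vector field in a suitable
semicircular generating system. More generally, for $\var$ in a dense
$G_\delta$ set, every automorphism is a product of eight conjugates of $\var$.
The group is uniformly perfect, has no proper subgroup of countable index, and
the union of its proper normal subgroups is meager. It is also contractible.
\end{quote}

\setcounter{section}{-1}
\section{Introduction}

In [21] Voiculescu studied $\Aut(L(F(n)))$ infinitesimally. He showed that a
self-adjoint polynomial vector field $K$ orthogonal to the cyclic gradients
exponentiates to a one-parameter group $\exp(tD_K)$. He also showed that, for a
semicircular system, these fields are dense among all infinitesimal
trace-preserving deformations. So the group has a large Lie algebra. This paper
is about the global question which that result raises: which automorphisms can
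be obtained by composing one-parameter groups?

Noncommutative vector fields have since been used in free transport
([8],[12]), and they drive the recent proof that the factors $L(F(n))$,
$2\le n\le\infty$, are all isomorphic ([15],[17]). These works construct
particular isomorphisms. An arbitrary automorphism is harder to reach. It need
have no regularity with respect to given generators, and there is nothing like
Connes' classification [3] in the hyperfinite case. To our knowledge it was not
known whether $\Aut(L(F(n)))$ is generated by one-parameter subgroups, or
whether it has a nontrivial abelian quotient.

We show that {\it every automorphism of a free group factor is a product of
eight flips}, a flip being the involution which exchanges the two sides of a
decomposition $L(F(\infty))*L(F(\infty))$. Each flip is of the form
$\exp(\pi D_K)$, where $K$ is the infinitesimal rotation in the first two
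variables of some semicircular generating system. No closure is taken in this
statement.

The same proof shows that {\it for a generic automorphism $\var$, every
automorphism is a product of eight conjugates of $\var$}. We also show that
every nontrivial automorphism which preserves a decomposition into two free
group factors normally generates the whole group. The main argument is carried
out for $L(F(\infty))$ and uses nothing recent. The isomorphism theorem of [15]
enters only in the last two sections.

The model for such results is the theorem of Halmos and Kakutani [9] on
products of symmetries in Hilbert space. For the unitary group of a II$_1$
factor, and hence for inner automorphisms, see [2],[10],[6]. The closest
statement is the algebraic one for the automorphism group of $F(\infty)$, which
is generated by involutions and is perfect (see [19]). In that setting the image
of a generator involves only finitely many generators, and this fails for the
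von Neumann algebra.

As in the work of Lascar [14] and Tent and Ziegler [18], we use Baire category.
The problem becomes that of removing a very small, but otherwise arbitrary,
error $\rho$ from a product $x_1x_2x_3x_4$ by a small change of the factors. If
$x_4$ carried the support of $\rho$ to a free position, it would be enough to
conjugate $x_4$ by $\rho$. This displacement device goes back to Anderson [1].
But the factors are already prescribed on a large finite set, which they need
not displace. The new point is that a braid move of Hurwitz [11] produces the
displacement without changing the product, and that after the correction
another such move is still available.

We do not prove that $\Out(L(F(n)))$ is simple. Nor do we prove that the
polynomial fields of one fixed semicircular system generate a dense subgroup.

There are six further sections. Section 1 fixes notation and states the results
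we quote. Section 2 contains two approximation lemmas and introduces absorbing
automorphisms. Section 3 is about braid moves on quadruples. Section 4 proves the
theorem on products of conjugates. Section 5 applies it to exponentials and
records the contractibility of the group. Section 6 deals with normal subgroups.

\section{Preliminaries}

\subsection{Semicircular systems}

Let $H$ be a separable real Hilbert space of infinite dimension. Let
$M\cong L(F(\infty))$ be generated by the semicircular elements $s(\xi)$,
$\xi\in H$, and let $\tau$ be its trace (see [22]). The map $s$ is linear,
$|s(\xi)|_2=\|\xi\|$, and orthogonal subspaces generate free subalgebras. An
isometry $j$ of $H$ induces a trace-preserving endomorphism of $M$, which we
also call $j$.

Trace-preserving isomorphisms of the terms of a free product extend to the free
product. So for $\alpha\in\Aut(M)$ there is an automorphism $j_*\alpha$ which
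equals $j\alpha j^{-1}$ on $j(M)$ and fixes $s(\xi)$ for $\xi\perp jH$.
Explicitly,
\begin{equation}\label{comp}
(j_*\alpha)s(\xi)=j\alpha\,s(j^*\xi)+s(\xi-jj^*\xi),\qquad
(j_*\alpha)\,j=j\,\alpha .
\end{equation}

\subsection{Topologies}

Let $\End(M)$ be the set of unital trace-preserving $*$-endomorphisms of $M$,
with the topology of pointwise convergence in $|\cdot|_2$. It is a Polish space.
Convergence may be tested on generators, and composition is jointly continuous.
With the induced topology $G=\Aut(M)$ is a Polish group. By (\ref{comp}),
$\alpha\mapsto j_*\alpha$ is continuous.

An endomorphism $\theta$ is onto as soon as every generator is at
$L^2$-distance zero from $\theta(M)$. This is seen by applying the conditional
expectation onto $\theta(M)$.

\subsection{Flips}

An involution $\sigma\in G$ is a {\it flip} if $M=P*\sigma(P)$ for some
subalgebra $P\cong L(F(\infty))$. All flips are conjugate. They are the
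conjugates of the automorphism induced by an orthogonal involution of $H$ with
both eigenspaces of infinite dimension. In particular $\sigma*\sigma$ is a flip,
and so is $\sigma*\id$, where $\id$ is the identity of $L(F(m))$,
$1\le m\le\infty$.

In sections 5 and 6 we shall use the following theorem of OpenAI [15]. A
separate proof is given by Shlyakhtenko in [17].

\medskip\noindent{\bf Isomorphism theorem.}
{\it $L(F(n))\cong L(F(\infty))$ for every $n\ge2$.}

\subsection{Category}

We need three standard facts (see [13]).

a) Let $f:Z\to G$ be continuous, where $Z$ is a nonempty Polish space. Suppose
the image of every nonempty open set is somewhere dense. Then the image of a
comeager set is not meager. Indeed, the preimage of a closed nowhere dense set is
closed and has empty interior.

b) Analytic sets have the Baire property. If $G$ has a dense conjugacy class,
then a conjugation-invariant set with the Baire property is meager or comeager
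([13, 21.6 and 8.46]).

c) If $X\subset G$ is comeager then $XX=G$, because $X\cap gX^{-1}$ is nonempty
for every $g$.

\section{Absorbing automorphisms}

\para{2.1} We index an orthonormal basis of $H$ by $E=\Z\times\N$, and write
$s_e$, $e\in E$, for the corresponding semicircular system. Injections
$E\to E$ act on $M$ as in 1.1. For $J\subset\Z$ let $M(J)$ be generated by the
$s_e$ with $e\in J\times\N$. We put
\[
M_{\ge t}=M([t,\infty)),\qquad M_{\le t}=M((-\infty,t]),\qquad
M_k=M([-k,k]),
\]
and $E_k=[-k,k]\times\N$. Each $M_k$ has infinitely many generators, and
$\bigcup_kM_k$ is dense in $M$.

Let $G_k$ be the group of automorphisms which map $M_k$ onto itself and fix
$s_e$ for $e\notin E_k$. Let $G_f=\bigcup_kG_k$. This group contains the
finitary permutations of $E$. For $\alpha\in G_k$ and all $t$ we have
\begin{equation}\label{prop}
\alpha(M_{\ge t})\subset M_{\ge t-2k},\qquad
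\alpha(M_{\le t})\subset M_{\le t+2k}.
\end{equation}

\para{2.2 Lemma.} {\it Let $j:E\to E$ be an injection which fixes a finite set
$W$ pointwise, and let $g,h\in G$ satisfy $hj=jg$. Then there are finitary
permutations $\pi_\nu$ of $E$, fixing $W$ pointwise, such that
$\pi_\nu h\pi_\nu^{-1}\to g$.}

\pf Let $W_\nu\supset W$ be finite sets increasing to $E$. Choose a finitary
permutation $\pi_\nu$ with $\pi_\nu j(e)=e$ for $e\in W_\nu$. It fixes $W$, and
$\pi_\nu j\to\id$ in $\End(M)$. For $e\in W_\nu$ we have
\[
\pi_\nu h\pi_\nu^{-1}(s_e)=\pi_\nu hj(s_e)=\pi_\nu j\,g(s_e),
\]
and the last expression tends to $g(s_e)$. \qed

\para{2.3 Corollary.} {\it $G$ has a dense conjugacy class.}

\pf Let $(\alpha_i)$ be dense in $G$, and let $j_i:E\to E$ be injections whose
ranges partition $E$. There is $h\in G$ with $hj_i=j_i\alpha_i$ for all $i$.
Apply Lemma 2.2. \qed

\para{2.4 Lemma.} {\it Let $p\in G_k$, let $W\subset E_k$ be finite, and let $O$
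be a neighborhood of the identity in $G$. There is a bijection $j:E\to E_k$,
fixing $W$ pointwise, such that $p^{-1}(j_*p)\in O$.}

\pf Let $W_\nu\supset W$ be finite sets increasing to $E_k$, and let
$j_\nu:E\to E_k$ be a bijection fixing $W_\nu$ pointwise. Then $j_\nu(a)\to a$
for $a\in M_k$. For $e\in W_\nu$ we have $(j_{\nu*}p)(s_e)=j_\nu p(s_e)$. This
tends to $p(s_e)$, because $p(s_e)\in M_k$. For $e\notin E_k$ both
$j_{\nu*}p$ and $p$ fix $s_e$. Hence $j_{\nu*}p\to p$. \qed

\para{2.5 Definition.} Let $\sigma$ be a flip and let $\iota:M\to M*M$ be the
inclusion of the first term. We call $\var\in G$ {\it absorbing} if there are
isomorphisms $\Psi_\nu:M\to M*M$ such that, pointwise in $|\cdot|_2$,
\[
\Psi_\nu\to\iota,\qquad \Psi_\nu\var\Psi_\nu^{-1}\to\var*\sigma .
\]
This does not depend on the choice of $\sigma$ and is invariant under
conjugation. It is an equivariant form of the approximation property in
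[17, Proposition 1.1].

\para{2.6 Lemma.} {\it Flips are absorbing. The absorbing automorphisms form a
dense $G_\delta$ subset of $G$.}

\pf Consider $\alpha*\sigma$ acting on $M*M\cong M$, where $\alpha\in G$ and
$\sigma$ comes from a fixed-point-free involution of $E$. There are equivariant
bijections $E\to E\sqcup E$ which agree with the first inclusion on larger and
larger finite sets. Apply them to the second term, and apply the identity to the
first. We get isomorphisms which converge to the inclusion and which intertwine
$\alpha*\sigma$ exactly with $(\alpha*\sigma)*\sigma$. So $\alpha*\sigma$ is
absorbing. Taking $\alpha=\sigma$ shows that flips are absorbing. By Lemma 2.2
every $\alpha$ is a limit of conjugates of $\alpha*\sigma$, which gives density.

Fix $\varepsilon>0$ and finite sets $F\subset M$, $F'\subset M*M$. Consider the
$\var$ for which some isomorphism $\Psi$ satisfies
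\[
|\Psi a-\iota a|_2<\varepsilon\ \ (a\in F),\qquad
|\Psi\var\Psi^{-1}b-(\var*\sigma)b|_2<\varepsilon\ \ (b\in F').
\]
They form an open set. The absorbing automorphisms are the intersection of
countably many such sets. \qed

\section{Braid moves on quadruples}

\para{3.1} Throughout this section $\var$ is a fixed absorbing automorphism.
A {\it marked automorphism} is a pair $z=(x,\theta)\in G\times\End(M)$ with
$x\theta=\theta\var$. These pairs form a closed set $\MM$, hence a Polish space.
The group $G$ acts continuously on $\MM$ by
\[
\gamma\cdot(x,\theta)=(\gamma x\gamma^{-1},\gamma\theta).
\]
If $\theta$ is onto, then $x$ is conjugate to $\var$.

Let $r$ and $T$ be the permutations $r(t,i)=(1-t,i)$ and $T(t,i)=(t+1,i)$ of
$E$. Let $\Gamma$ be the subgroup of $G$ generated by $G_f$, $r$ and $T$. The
subgroup $G_f$ is normal in $\Gamma$.

The intervals $J_\ell=[1-\ell,\ell]$, $\ell\ge1$, are invariant under
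$t\mapsto1-t$. Given an isomorphism $\theta:M\to M(J_\ell)$, let $x$ be
$\theta\var\theta^{-1}$ on $M(J_\ell)$ and $r$ on $M(\Z\setminus J_\ell)$. Then
$(x,\theta)\in\MM$ and $x\in G_f\,r$. We call such a pair {\it basic}. A marked
automorphism is {\it admissible} if it is $\gamma\cdot z$ with
$\gamma\in\Gamma$ and $z$ basic.

If $(x,\theta)$ is admissible, then $x$ and $x^{-1}$ lie in $G_f\,T^arT^{-a}$
for some $a\in\Z$. By (\ref{prop}) there is an integer $R\ge0$ such that, for
all $t$,
\begin{equation}\label{rev}
x^{\pm1}(M_{\ge t})\subset M_{\le R-t},\qquad
x^{\pm1}(M_{\le t})\subset M_{\ge -R-t}.
\end{equation}

\para{3.2 Lemma.} {\it Let $(x,\theta)$ be admissible and let $k\ge0$. Then
$(x,\theta)$ is a limit of admissible pairs $(x_\nu,\theta_\nu)$ such that
$x_\nu\in G_f\,x$ and $\theta_\nu(M)\supset M_k$.}

\pf Each element of $\Gamma$ maps $M_k$ into some $M_{k'}$ and normalizes
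$G_f$. So we may assume that $(x,\theta)$ is basic, with $\theta(M)=M(J_\ell)$.
Choose $\ell'>\max(\ell,k)$. On $M(J_{\ell'}\setminus J_\ell)$ the automorphism
$x$ is a flip. Hence there is an isomorphism $\Lambda:M*M\to M(J_{\ell'})$ with
\[
\Lambda\iota=\theta,\qquad \Lambda(\var*\sigma)=x\Lambda .
\]
With $\Psi_\nu$ as in 2.5, let $(x_\nu,\theta_\nu)$ be the basic pair determined
by $\theta_\nu=\Lambda\Psi_\nu$. Then $\theta_\nu\to\theta$, and
$\theta_\nu(M)=M(J_{\ell'})\supset M_k$. On $M(J_{\ell'})$ we have
$x_\nu=\Lambda\Psi_\nu\var\Psi_\nu^{-1}\Lambda^{-1}\to x$. On the other
generators $x_\nu=x$. Both $x_\nu$ and $x$ lie in $G_f\,r$. \qed

\para{3.3} We call $c\in G$ {\it advancing} if there is an integer $R\ge0$ such
that, for all $m\ge0$ and all $t$,
\begin{equation}\label{adv}
c^m(M_{\ge t})\subset M_{\ge t+m-R},\qquad
c^{-m}(M_{\le t})\subset M_{\le t-m+R}.
\end{equation}
By (\ref{prop}) this property is invariant under conjugation by $G_f$. It holds
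with $R=0$ if $c(M_{\ge t})\subset M_{\ge t+1}$ and
$c^{-1}(M_{\le t})\subset M_{\le t-1}$ for all $t$. For instance, $T$ is
advancing.

\medskip{\bf Lemma.} {\it Suppose $x$ and $\tilde x$ satisfy {\rm(\ref{rev})}
and $c$ satisfies {\rm(\ref{adv})}, with the same $R$. Let $m\ge0$ and
$y=c^mxc^{-m}$. Then
\begin{equation}\label{far}
y^{\pm1}(M_{\le t})\subset M_{\ge 2m-t-3R}\qquad\mbox{for all }t .
\end{equation}
If $m>2R$, then $y\tilde x$ is advancing.}

\pf We have
\[
y^{\pm1}(M_{\le t})\subset c^mx^{\pm1}(M_{\le t-m+R})
\subset c^m(M_{\ge m-t-2R})\subset M_{\ge2m-t-3R}.
\]
Using this and (\ref{rev}) for $\tilde x$, we get
\begin{eqnarray*}
y\tilde x(M_{\ge t})&\subset&y(M_{\le R-t})\ \subset\ M_{\ge t+2m-4R},\\
\tilde x^{-1}y^{-1}(M_{\le t})&\subset&\tilde x^{-1}(M_{\ge 2m-t-3R})
\ \subset\ M_{\le t-2m+4R}.
\end{eqnarray*}
For $m>2R$ this is the sufficient condition stated above. \qed

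\para{3.4} For a quadruple $z=(z_1,z_2,z_3,z_4)\in\MM^4$, with
$z_i=(x_i,\theta_i)$, put
\[
\Pi(z)=x_1x_2x_3x_4 .
\]
The map $\Pi$ is continuous. For the diagonal action of $G$ we have
$\Pi(\gamma\cdot z)=\gamma\Pi(z)\gamma^{-1}$. Writing $c=x_1x_2$ and
$p=\Pi(z)$, we define for $m\in\Z$ the {\it braid move}
\[
B_m(z)=\big(c^m\cdot z_2,\ z_3,\ z_4,\ p^{-1}c^m\cdot z_1\big).
\]
It is the composition of the two maps
\[
z\mapsto(c^m\cdot z_1,\,c^m\cdot z_2,\,z_3,\,z_4),\qquad
z\mapsto(z_2,\,z_3,\,z_4,\,p^{-1}\cdot z_1).
\]
The first preserves $c$ and $p$, and its inverse is the same map with $-m$. The
second preserves $p$, since $x_2x_3x_4\,p^{-1}x_1p=p$, and its inverse is
$z\mapsto(p\cdot z_4,z_1,z_2,z_3)$. Thus {\it $B_m$ is a homeomorphism of
$\MM^4$ which preserves $\Pi$ and commutes with the action of $G$.}

We call $z$ {\it ready} if the four $z_i$ are admissible, $\Pi(z)\in G_f$, and
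$x_1x_2$ is advancing. The set of ready quadruples is invariant under $G_f$.

\para{3.5 Lemma.} {\it Ready quadruples exist. If $z$ is ready and
$\Pi(z)\in G_k$, then for all large $m$ the quadruple $z'=B_m(z)$ is ready and
its fourth automorphism satisfies
\[
x_4'(M_k)\subset M_{\ge k+1}.
\]}

\pf Let $z_0=(x_0,\theta_0)$ be basic and consider
$(T^m\cdot z_0,\,z_0,\,z_0,\,T^m\cdot z_0)$. Since $x_0\in G_f\,r$ and $r^2=\id$,
its product lies in $G_f$. By Lemma 3.3 with $c=T$, the product of its first two
automorphisms is advancing for large $m$.

Now let $z$ be ready. The elements $c$ and $p$ lie in $\Gamma$, so the entries of
$z'$ are admissible. Also $\Pi(z')=p\in G_f$. Choose one $R$ for
$x_1,x_2,x_3$ and $c$, and put $y_i=c^mx_ic^{-m}$ for $i=1,2$. Then
$x_1'x_2'=y_2x_3$, which is advancing for $m>2R$ by Lemma 3.3.

Finally $x_4'=p^{-1}y_1p$. The automorphism $p$ preserves $M_k$ and fixes
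$M_{\ge k+1}$ pointwise. By (\ref{far}), $y_1(M_k)\subset M_{\ge k+1}$ as soon
as $2m>2k+3R$. \qed

\para{3.6} We call $z$ {\it good} if $B(z)$ is ready for some composition $B$,
possibly empty, of braid moves. The set of good quadruples is invariant under
$G_f$ and is mapped into itself by each $B_m^{-1}$. Let $Z$ be its closure in
$\MM^4$. This is a nonempty Polish space.

\section{Products of conjugates}

We keep the notation of section 3.

\para{4.1 Proposition.} {\it Let $z$ be good and let $U$ be a neighborhood of
$z$ in $\MM^4$. Then $\{\Pi(y)\mid y\in U,\ y\mbox{ good}\}$ is dense in some
neighborhood of $\Pi(z)$.}

\pf Replacing $z$ and $U$ by $B(z)$ and $B(U)$, we may assume that $z$ is ready.
Put $p=\Pi(z)$. The action of $G$ is continuous, and every neighborhood of the
identity contains the pointwise stabilizer of finitely many $s_e$. Hence there
are an open set $U_0\ni z$ and a finite set $W\subset E$ such that
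\begin{equation}\label{U0}
\pi\cdot U_0\subset U\quad\mbox{for every permutation $\pi$ of $E$ fixing $W$
pointwise.}
\end{equation}
Choose $k$ with $p\in G_k$ and $W\subset E_k$. Then choose $m$ as in Lemma 3.5,
and let $z'=B_m(z)$.

For $\rho\in G_k$ put
\[
z'(\rho)=(z_1',\ z_2',\ z_3',\ \rho^{-1}\cdot z_4').
\]
Its entries are admissible, and the first two are those of $z'$. Its product is
\[
\Pi(z'(\rho))=p\,\big((x_4')^{-1}\rho^{-1}x_4'\big)\,\rho\ \in\ G_f .
\]
So $z'(\rho)$ is ready. The automorphism $x_4'\rho$ maps $M_k$ into
$M_{\ge k+1}$, where $\rho^{-1}$ is the identity. Therefore
\begin{equation}\label{exact}
\Pi(z'(\rho))(a)=p\rho(a)\qquad\mbox{for all }a\in M_k .
\end{equation}

Let $O$ be an open neighborhood of the identity in $G$ such that
$z'(\rho)\in B_m(U_0)$ for $\rho\in O\cap G_k$. Take $j:E\to E_k$ from
Lemma 2.4, and put
\[
V=\{g\in G\mid p^{-1}(j_*g)\in O\}.
\]
This is an open neighborhood of $p$.

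Let $g\in V$. Then $\rho=p^{-1}(j_*g)$ lies in $O\cap G_k$, so
$y=B_m^{-1}(z'(\rho))$ is a good quadruple in $U_0$. By (\ref{exact}), $\Pi(y)$
agrees with $j_*g$ on $M_k=j(M)$. That is, $\Pi(y)\,j=j\,g$. Lemma 2.2 gives
finitary permutations $\pi_\nu$, fixing $W$ pointwise, with
\[
\Pi(\pi_\nu\cdot y)=\pi_\nu\Pi(y)\pi_\nu^{-1}\to g .
\]
The quadruples $\pi_\nu\cdot y$ are good because $\pi_\nu\in G_f$, and they lie
in $U$ by (\ref{U0}). \qed

\para{4.2 Proposition.} {\it The quadruples whose four markings $\theta_i$ are
onto form a comeager subset of $Z$.}

\pf The use of category to obtain surjectivity follows [17, Proposition 1.1].
Fix $i\in\{1,2,3,4\}$, $e\in E$ and $\varepsilon>0$. The set
\[
\Omega=\{z\in Z\mid\dist_2(s_e,\theta_i(M))<\varepsilon\}
\]
is open in $Z$. By 1.2 it suffices to show that every good $z$ lies in its
closure.

Let $B$ be a composition of braid moves such that $z'=B(z)$ is ready. Each move
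permutes the four positions cyclically and acts on the entries by words in the
$x$'s. By Lemma 3.5 we may append up to three further moves, keeping $z'$ ready,
so that position $i$ is carried to position $4$. Then there is a continuous map
$w:\MM^4\to G$ such that the $i$-th entry of $B^{-1}(y)$ is $w(y)\cdot y_4$ for
every $y\in\MM^4$.

Choose $k$ with $\dist_2(w(z')^{-1}(s_e),M_k)<\varepsilon$. Apply Lemma 3.2 to
the fourth entry of $z'$ and leave the other three unchanged. We get quadruples
$y_\nu\to z'$ whose fourth marking has range containing $M_k$. They are ready,
since the first two entries are unchanged and the product remains in $G_f$.

Thus $B^{-1}(y_\nu)$ is good and tends to $z$. The range of its $i$-th marking
contains $w(y_\nu)(M_k)$, and
\[
\dist_2\big(s_e,w(y_\nu)(M_k)\big)=\dist_2\big(w(y_\nu)^{-1}(s_e),M_k\big)
<\varepsilon
\]
for large $\nu$. \qed

\para{4.3 Theorem.} {\it Let $\var$ be an absorbing automorphism of
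$M=L(F(\infty))$. The products of four conjugates of $\var$ form a comeager
subset of $\Aut(M)$, and every automorphism of $M$ is a product of eight
conjugates of $\var$. This applies to flips, and to all $\var$ in a dense
$G_\delta$ subset of $\Aut(M)$.}

\pf Let $X$ be the set of products of four conjugates of $\var$. It is analytic
and invariant under conjugation. Good quadruples are dense in $Z$. So by
Proposition 4.1 the image under $\Pi$ of every nonempty open subset of $Z$ is
somewhere dense. By Proposition 4.2, $\Pi$ maps a comeager subset of $Z$ into
$X$. Hence $X$ is not meager, by 1.4a). It is then comeager, by 1.4b) and
Corollary 2.3, and $XX=G$ by 1.4c). The last assertion is Lemma 2.6. \qed

\para{4.4 Remark.} The argument uses only that $M$ is the free product of
countably many copies of one tracial algebra. Replacing each $W^*(s_e)$ by a
copy of a tracial von Neumann algebra $N$ with separable predual, we get
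Theorem 4.3 for the trace-preserving automorphisms of $N*N*\cdots$. A flip is
then an involution exchanging two free copies of this algebra which together
generate it.

\section{Exponentials}

From now on we use the isomorphism theorem to identify $M$ with any $L(F(n))$,
$2\le n\le\infty$.

\para{5.1} Let $n\ge4$ and let $s=(s_1,\dots,s_n)$ be a semicircular system
generating $M$. The vector field
\[
K(s)=(-s_2,\ s_1,\ 0,\dots,0)
\]
is self-adjoint and trace-preserving in the sense of [21]. The group
$\exp(tD_{K(s)})$ rotates $s_1,s_2$ through the angle $t$ and fixes the other
generators.

\medskip{\bf Lemma.} {\it For each $n\ge4$, the flips of $M$ are exactly the
automorphisms $\exp(\pi D_{K(s)})$, where $s$ runs over the semicircular
$n$-tuples which generate $M$.}

\pf The automorphism $\exp(\pi D_{K(s)})$ changes the signs of $s_1$ and $s_2$.
So it exchanges the two free subalgebras
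\[
W^*(s_3+s_1,\,s_4+s_2)\quad\mbox{and}\quad W^*(s_3-s_1,\,s_4-s_2),
\]
and fixes $s_5,\dots,s_n$. These subalgebras are isomorphic to
$L(F(2))\cong L(F(\infty))$, so by 1.3 it is a flip. Every flip is conjugate to
this one, and conjugation by $\gamma$ replaces $s$ by $\gamma(s)$. \qed

\para{5.2} Combining this lemma with Theorem 4.3 gives our main result.

\medskip{\bf Theorem.} {\it Let $M$ be a free group factor and let $n\ge4$. For
every automorphism $\alpha$ of $M$ there are semicircular $n$-tuples
$s^{(1)},\dots,s^{(8)}$, each generating $M$, such that
\[
\alpha=\exp\big(\pi D_{K(s^{(1)})}\big)\cdots\exp\big(\pi D_{K(s^{(8)})}\big).
\]
In particular, the conjugates of a single one-parameter group of rotations
generate $\Aut(M)$ as an abstract group.}

\para{5.3 Corollary.} {\it Let $M$ be a free group factor.

\smallskip
{\rm a)} Every element of $\Aut(M)$, and hence of $\Out(M)$, is a product of
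four commutators.

{\rm b)} $\Aut(M)$ and $\Out(M)$ have no proper subgroup of finite or countable
index.}

\pf a) A product of two flips has the form
$\sigma\gamma\sigma\gamma^{-1}=\sigma\gamma\sigma^{-1}\gamma^{-1}$.

b) A proper subgroup of at most countable index gives a nontrivial homomorphism
from $G$ to the permutation group of $\N$. Restrict it to the orthogonal group
$O(H)\subset G$. Tsankov [20] proved that every homomorphism from $O(H)$, with
the strong topology, to a separable topological group is continuous. Since $O(H)$
is connected and the target is totally disconnected, the restriction is trivial.
The kernel therefore contains a flip, and is all of $G$ by Theorem 4.3. This is a
contradiction. \qed

\para{5.4 Remark.} The number eight is probably not optimal, but it cannot be
replaced by two. A product of two involutions is conjugate to its inverse. Let
$u=q+i(1-q)$, where $q$ is a projection of trace $1/3$. No scalar multiple of $u$
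has the distribution of $u^*$, so $\Ad\,u$ is not conjugate to its inverse.

\para{5.5} Theorem 5.2 shows that $\Aut(M)$ is path connected. More is true, for
a simpler reason. The argument below is the one used by Dixmier and Douady [5]
for the unitary group of Hilbert space. See [16] and [4] for related
contractibility results on automorphism groups.

\medskip{\bf Proposition.} {\it The automorphism group of a free group factor is
contractible.}

\pf Take $H=L^2([0,1];\mathbb R)$. For $0<t\le1$ let $j_t$ be the isometry of $H$
onto $L^2([0,t];\mathbb R)$ given by $(j_t\xi)(u)=t^{-1/2}\xi(u/t)$. Put
$h_t(\alpha)=(j_t)_*\alpha$ and $h_0(\alpha)=\id$. Then $h_1(\alpha)=\alpha$.

Both $j_t$ and $j_t^*$ are strongly continuous in $t$. So by (\ref{comp}) the
map $(t,\alpha)\mapsto h_t(\alpha)$ is continuous for $t>0$. The same formula
gives
\[
|h_t(\alpha)s(\xi)-s(\xi)|_2\le2\|j_t^*\xi\| .
\]
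The right side does not depend on $\alpha$ and tends to $0$ as $t\to0$. \qed

\medskip
If $Y$ is a tuple generating $M$, then $\alpha\mapsto\alpha(Y)$ is a
homeomorphism of $\Aut(M)$ onto the automorphic orbit $AO(Y)$ of [21], taken with
the $L^2$-metric. So these orbits are contractible as well.

\section{Normal subgroups}

\para{6.1} We call $\var\in G$ {\it decomposable} if $M=P*Q$, where $P$ and $Q$
are free group factors, $\var(P)=P$ and $\var(Q)=Q$. Here are two families of
examples in $L(F(n))$, $n\ge4$. Every orthogonal transformation of a semicircular
generating system is decomposable, since it has an invariant plane. So is
$\exp(tD_K)$, if $K$ is a self-adjoint trace-preserving polynomial field in
$s_1,\dots,s_{n-2}$, extended by zero on the last two generators.

\para{6.2 Theorem.} {\it Let $M$ be a free group factor and let $\NN$ be a normal
subgroup of $\Aut(M)$, not assumed closed. If $\NN$ contains an absorbing
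automorphism, or a decomposable automorphism other than the identity, then
$\NN=\Aut(M)$. In particular, the union of all proper normal subgroups of
$\Aut(M)$ is meager.}

\pf The absorbing case and the last assertion follow from Theorem 4.3 and
Lemma 2.6. Let $\var\in\NN$ be decomposable and different from the identity. We
may assume $\var|_P\ne\id$. It suffices to find a flip in $\NN$.

First note that an automorphism $\beta\ne\id$ of $P$ moves some unitary to a
non-multiple of itself. Indeed, if $\beta(u)=\lambda u$ and $\tau(u)\ne0$, then
$\lambda=1$, and the unitaries of nonzero trace generate $P$.

Choose a unitary $u\in P$ such that $\var(u)u^*$ is not a scalar. The commutator
of $\var$ with $(\Ad\,u)*\id_Q$ is
\[
\psi=\big(\Ad\,\var(u)u^*\big)*\id_Q\ \in\ \NN ,
\]
and $\psi|_P\ne\id$. Write $Q=W^*(b)*Q'$, with $b$ a Haar unitary and
$Q'\cong L(F(\infty))$. Put $P'=P*Q'$. Then $\psi$ preserves $P'$ and fixes $b$.

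For a unitary $w\in P'$, the element $wb$ is a Haar unitary free from $P'$. So
there is an automorphism $t_w$ of $M$ which fixes $P'$ pointwise and sends $b$ to
$wb$. We have
\[
t_wt_{w'}=t_{w'w},\qquad \psi t_w\psi^{-1}=t_{\psi(w)} .
\]
Hence $\{w\mid t_w\in\NN\}$ is a normal subgroup of the unitary group of $P'$. It
contains $w^*\psi(w)$ for every unitary $w\in P'$, and so contains a non-scalar
element.

By de la Harpe's theorem [10], the unitary group of a II$_1$ factor is simple
modulo scalars. So our subgroup contains a scalar multiple of every unitary in
$P'$. Choose free Haar unitaries $b_1,b_2,\dots$ generating $P'$. After
multiplying $b_1$ by a scalar we have $t_{b_1}\in\NN$.

Put $b_0=b$. Then $t_{b_1}$ is the Nielsen transformation $b_0\mapsto b_1b_0$ of
the free group on $b_0,b_1,\dots$. Conjugating by permutations and inversions of
the generators, we find all the transformations $b_i\mapsto b_l^{\pm1}b_i$ and
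$b_i\mapsto b_ib_l^{\pm1}$, $i\ne l$, in $\NN$. For $i,l\le3$ these generate the
group of automorphisms of $F(4)$ which have determinant one on the
abelianization (see [7]).

In particular $\NN$ contains the automorphism which exchanges $b_0$ with $b_1$
and $b_2$ with $b_3$, and fixes the other generators. It exchanges
$W^*(b_0,b_2)$ with $W^*(b_1,b_3)$. By 1.3 and the isomorphism theorem it is a
flip. \qed

\para{6.3 Remark.} Two natural questions are not settled by these methods.

The first is whether $\Out(L(F(n)))$ is simple, as $\Out$ of the hyperfinite
II$_1$ factor is [3]. By Theorem 6.2 it would be enough, and it is also
necessary, that the normal subgroup generated by any outer automorphism together
with the inner automorphisms contain a nontrivial decomposable element.

The second concerns Theorem 5.2, where the semicircular system changes from one
factor to the next. We do not know whether the exponentials of the polynomial
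fields of one fixed system generate a dense subgroup.

\newpage
\begin{center}{\bf References}\end{center}
\begin{description}
\item{[1]} R.D.Anderson, The algebraic simplicity of certain groups of
homeomorphisms. {\it Amer. J. Math.} {\bf 80} (1958), 955--963.

\item{[2]} M.Broise, Commutateurs dans le groupe unitaire d'un facteur.
{\it J. Math. Pures Appl.} {\bf 46} (1967), 299--312.

\item{[3]} A.Connes, Outer conjugacy classes of automorphisms of factors.
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 8} (1975), 383--419.

\item{[4]} M.Dadarlat and U.Pennig, A Dixmier--Douady theory for strongly
self-absorbing $C^*$-algebras. {\it J. Reine Angew. Math.} {\bf 718} (2016),
153--181.

\item{[5]} J.Dixmier and A.Douady, Champs continus d'espaces hilbertiens et de
$C^*$-alg\`ebres. {\it Bull. Soc. Math. France} {\bf 91} (1963), 227--284.

\item{[6]} P.A.Dowerk and A.Thom, Bounded normal generation and invariant
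automatic continuity. {\it Adv. Math.} {\bf 346} (2019), 124--169.

\item{[7]} S.M.Gersten, A presentation for the special automorphism group of a
free group. {\it J. Pure Appl. Algebra} {\bf 33} (1984), 269--279.

\item{[8]} A.Guionnet and D.Shlyakhtenko, Free monotone transport.
{\it Invent. Math.} {\bf 197} (2014), 613--661.

\item{[9]} P.R.Halmos and S.Kakutani, Products of symmetries.
{\it Bull. Amer. Math. Soc.} {\bf 64} (1958), 77--78.

\item{[10]} P.de la Harpe, Simplicity of the projective unitary groups defined by
simple factors. {\it Comment. Math. Helv.} {\bf 54} (1979), 334--345.

\item{[11]} A.Hurwitz, Ueber Riemann'sche Fl\"achen mit gegebenen
Verzweigungspunkten. {\it Math. Ann.} {\bf 39} (1891), 1--61.

\item{[12]} D.Jekel, W.Li and D.Shlyakhtenko, Tracial smooth functions of
non-commuting variables and the free Wasserstein manifold.
{\it Dissertationes Math.} {\bf 580} (2022).

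\item{[13]} A.S.Kechris, {\it Classical Descriptive Set Theory}.
(Springer-Verlag, 1995).

\item{[14]} D.Lascar, Les automorphismes d'un ensemble fortement minimal.
{\it J. Symbolic Logic} {\bf 57} (1992), 238--251.

\item{[15]} OpenAI, An isomorphism of the free group factors. Preprint (2026),
github.com/openai/math.

\item{[16]} S.Popa and M.Takesaki, The topological structure of the unitary and
automorphism groups of a factor. {\it Comm. Math. Phys.} {\bf 155} (1993),
93--101.

\item{[17]} D.Shlyakhtenko, On the isomorphism of semicircular algebras.
Preprint (2026), arXiv:2610.19590.

\item{[18]} K.Tent and M.Ziegler, On the isometry group of the Urysohn space.
{\it J. London Math. Soc.} {\bf 87} (2013), 289--303.

\item{[19]} V.Tolstykh, On Bergman's property for the automorphism groups of
relatively free groups. arXiv:math/0406586.

\item{[20]} T.Tsankov, Automatic continuity for the unitary group.
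{\it Proc. Amer. Math. Soc.} {\bf 141} (2013), 3673--3680.

\item{[21]} D.Voiculescu, Cyclomorphy. {\it Int. Math. Res. Not.} (2002), no.~6,
299--332.

\item{[22]} D.Voiculescu, K.J.Dykema and A.Nica, {\it Free Random Variables},
CRM Monograph Series vol.~1. (AMS, Providence, RI, 1992).
\end{description}
\end{document}
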